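\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\u}{{\bf u}}
\renewcommand{\d}{{\bf d}}
\newcommand{\f}{{\bf f}}
\newcommand{\g}{{\bf g}}
\newcommand{\e}{{\bf e}}
\newcommand{\vv}{{\bf v}}
\newcommand{\ww}{{\bf w}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\out}{{\rm out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Failure of partial regularity for forced LCF]
{Failure of partial regularity for forced nematic liquid crystal flow in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
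\keywords{Nematic liquid crystals, partial regularity, suitable weak solutions, Stokes paradox}
\subjclass[2020]{35Q35, 76A15, 35B44, 58E20}

\begin{document}

\begin{abstract}
We show that the partial regularity theories of the Navier--Stokes equations and of the harmonic map heat flow do not extend to their coupling, the simplified Ericksen--Leslie system with external forces. For every viscosity we construct a smooth bounded domain $\Omega\subset\R^3$, smooth initial data and arbitrarily small smooth forces such that the classical solution, under complete slip and Neumann conditions, blows up on a set of almost the full volume of $\Omega$. For these data there is no global suitable weak solution, and no global non-isothermal weak solution obeying the local laws of thermodynamics. Moreover, the singular set of a limit of classical solutions can have almost full space-time measure.
\end{abstract}

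\maketitle

\section{Introduction}

A nematic liquid crystal is a viscous fluid whose elongated molecules have a locally preferred direction. In the theory of Ericksen \cite{E} and Leslie \cite{Les} its state is given by a velocity $\u$ and a unit director $\d$. We study the simplified system of Lin \cite{L}, with a body force $\f$ and a field $\g$ acting on the director:
\begin{equation}\label{EL}
\left\{
\begin{array}{l}
\partial_t\u+\u\cdot\nabla\u+\nabla P=\mu\Delta\u-\nabla\cdot(\nabla\d\odot\nabla\d)+\f,\\
\nabla\cdot\u=0,\\
\partial_t\d+\u\cdot\nabla\d=\Delta\d+|\nabla\d|^2\d+\g-(\g\cdot\d)\d .
\end{array}\right.
\end{equation}
Here $(\u,\d):\Omega\times[0,1]\to\R^3\times\mathbb S^2$, $\mu>0$, and $(\nabla\d\odot\nabla\d)_{ij}=\partial_i\d\cdot\partial_j\d$. With $D\u$ the symmetric gradient, we impose the complete slip and Neumann conditions used by Feireisl--Fr\'emond--Rocca--Schimperna \cite{FFRS}:
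\begin{equation}\label{BC}
\u\cdot\nu=0,\qquad (D\u\,\nu)\times\nu=0,\qquad \partial_\nu\d=0\qquad\text{on }\partial\Omega .
\end{equation}

Each of the two equations coupled in \eqref{EL} has a partial regularity theory. For the Navier--Stokes equations, forces included, Caffarelli--Kohn--Nirenberg \cite{CKN} constructed suitable weak solutions and showed that their singular set has zero length. For the harmonic map heat flow in dimension three, the works of Struwe \cite{S}, Chen--Struwe \cite{CS} and Cheng \cite{Ch} give global solutions whose singular set has finite length at each time. A bounded force is a lower order term in the monotonicity formula on which these works rest.

For the Ginzburg--Landau approximation of \eqref{EL}, Lin--Liu \cite{LL1,LL2} proved existence and the analogue of \cite{CKN}; see Du--Hu--Wang \cite{DHW} and Koch \cite{K} for related results. For \eqref{EL} itself without forces, partially regular solutions exist in dimension two by Lin--Lin--Wang \cite{LLW} and Hong \cite{H}. In dimension three, Lin--Wang \cite{LW2} obtained global weak solutions when $\d_0$ takes values in a hemisphere. Du--Li--Wang \cite{DLW} extended this to flows with variable temperature, and Kortum--Wang \cite{KW} treated axisymmetric flows. Finite time singularities were found by Huang--Lin--Liu--Wang \cite{HLLW} and Lai--Lin--Wang--Wei--Zhou \cite{LLWWZ}. For the harmonic map flow, D\'avila--del Pino--Pesce--Wei \cite{DPPW} constructed blow-up along a circle.

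A basic open problem is whether, in dimension three and for unrestricted $\d_0$, the system has global weak solutions with a partial regularity theory of the above kind; see \cite[Question 2.2]{LW1}. A related problem is whether the local balance of total energy, which \cite{FFRS} establishes for a penalized model, can be kept under the constraint $|\d|=1$. We answer both in the negative when smooth forces are allowed. The blow-up set at the first singular time can have almost full volume, and then \emph{no} weak solution is partially regular in the above sense or satisfies the local energy inequality. The precise statement is Theorem \ref{main}.

The result has three limitations. The forces are $C^\infty$ through the singular time and as small as we wish, but they are not zero. The domain is a specially chosen small perturbation of a flat cell. The proof uses the slip condition. Thus we do not decide the unforced problem, or the no-slip problem considered in \cite{DLW,LW2}. Our directors are not confined to a hemisphere.

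The mechanism is the Stokes paradox. A harmonic map $\R^2\to\mathbb S^2$ of scale $\lambda$, extended along a curve, is a string of thickness $\lambda$ and tension $4\pi$. In the harmonic map flow such a string moves with speed equal to its curvature \cite{LW0}. In \eqref{EL} it drags the fluid along, and, as for a slender body \cite{Cox}, its speed is about $\mu^{-1}\log(1/\lambda)$ times its curvature. A string joining two walls that are tilted by an angle $\ep$ therefore slides with speed $\mu^{-1}\ep\log(1/\lambda)$. A tiny force suffices to change $\lambda$. So the string can be sent along any segment, in any prescribed time, by an arbitrarily small tilt and an arbitrarily small force. We make it travel an infinite distance in finite time.

Several ingredients have precedents. Topping \cite{T1} used a smooth non-analytic geometry to produce winding at a singularity, and in \cite{T2} he constructed reverse bubbling, which our weak solution also exhibits. The factorization of the linearized operator is classical; see e.g.\ \cite{RS}. Defining a smooth force as the residual of an approximate solution of infinite order is the strategy of C\'ordoba--Mart\'inez-Zoroa \cite{CM} and of the forced Navier--Stokes blow-up announced by OpenAI, for which see Lei--Ren \cite{LR}. We use no result from these works.

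Section 2 contains the energy laws, the weak formulation and the main theorem. In Section 3 we invert the linearized system at a harmonic map. In Section 4 we construct a string sliding in a wedge. The domain and the forces are built in Section 5, and the proof is completed in Section 6.

\section{Energy laws and weak formulation}

Write $\tau=\Delta\d+|\nabla\d|^2\d$, $e=\frac12(|\u|^2+|\nabla\d|^2)$ and $E(t)=\int_\Omega e$. Smooth solutions of \eqref{EL} satisfy, with equality,
\begin{equation}\label{local}
\partial_te+\nabla\cdot\Sigma\le-2\mu|D\u|^2-|\tau|^2+\f\cdot\u-\g\cdot\tau,
\end{equation}
where
$$\Sigma=(e+P)\u-2\mu(D\u)\u+(\nabla\d\odot\nabla\d)\u-(\nabla\d)^T(\partial_t\d+\u\cdot\nabla\d).$$
Under \eqref{BC} they also satisfy, with equality,
\begin{equation}\label{global}
E(t)+\int_0^t\!\!\int_\Omega\big(2\mu|D\u|^2+|\tau|^2\big)\le E(0)+\int_0^t\!\!\int_\Omega(\f\cdot\u-\g\cdot\tau).
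\end{equation}

\begin{Definition}
A pair $(\u,\d)$ is a \emph{weak solution} of \eqref{EL}, \eqref{BC} on $(0,T')$ with data $(\u_0,\d_0)$ if the following hold.
\begin{itemize}
\item[i)] $\u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $\nabla\cdot\u=0$, $\u\cdot\nu=0$, and $\d\in L^\infty_tH^1_x(\Omega,\mathbb S^2)$.
\item[ii)] There is $\tau\in L^2_tL^2_x$ such that, for a.e.\ $t$, $\Delta\d+|\nabla\d|^2\d=\tau$ and $\partial_\nu\d=0$ in the weak sense. Moreover $\partial_t\d+\u\cdot\nabla\d=\tau+\g-(\g\cdot\d)\d$ and $\d(0)=\d_0$.
\item[iii)] For all solenoidal $\varphi\in C_0^\infty(\overline\Omega\times[0,T'),\R^3)$ with $\varphi\cdot\nu=0$,
$$\iint\u\cdot\partial_t\varphi+(\u\otimes\u+\nabla\d\odot\nabla\d-2\mu D\u):\nabla\varphi+\f\cdot\varphi=-\int\u_0\cdot\varphi(0).$$
\item[iv)] Inequality \eqref{global} holds for a.e.\ $t$.
\end{itemize}
It is \emph{suitable} if, for some pressure, $\Sigma$ is locally integrable and \eqref{local} holds in the sense of distributions in $\Omega\times(0,T')$.
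\end{Definition}

\begin{Theorem}\label{main}
Let $\mu>0$, $\delta\in(0,1)$ and $m\ge1$. Let $K\subset(0,1)$ be a nonempty compact set with empty interior, and put $T=\min K$. There exist a smooth bounded domain $\Omega\subset\R^3$, a compact set $S\subset\overline\Omega$, a map $\d_0\in C^\infty(\overline\Omega,\mathbb S^2)$ and forces $\f,\g\in C^\infty(\overline\Omega\times[0,1],\R^3)$, with
$$|S|>(1-\delta)|\Omega|,\qquad\|\f\|_{C^m}+\|\g\|_{C^m}\le\delta,$$
and a weak solution $(\u,\d)$ on $(0,1)$ with data $(0,\d_0)$, such that:
\begin{enumerate}
\item $(\u,\d)$ is smooth outside $S\times K$, and $\nabla\d$ is unbounded near every point of $S\times K$.
\item $(\u,\d)$ is the weak limit, in the energy space, of solutions that are smooth on $\overline\Omega\times[0,1]$, have the same initial data, and whose forces converge to $(\f,\g)$ in $C^\infty$.
\item Every weak solution with these data and forces equals $(\u,\d)$ for $t<T$, and $\limsup_{(x,t)\to(x_0,T^-)}|\nabla\d|=\infty$ for every $x_0\in S$.
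\item For some nonnegative $\varphi\in C_0^\infty(\Omega)$, the quantity $\int\varphi\,e(t)$ has no limit as $t\uparrow T$. There is no suitable weak solution with these data and forces on $(0,T')$ for any $T'>T$.
\end{enumerate}
\end{Theorem}

If $K$ is a Cantor set with $|K|>1-\delta$, the singular set in (1) has Lebesgue measure greater than $(1-\delta)^2|\Omega|$.

In the non-isothermal model of \cite{DLW,FFRS} with constant viscosity, the temperature $\theta$ and the heat flux $\bf q$ do not enter \eqref{EL}. The first law, and the entropy inequality with $H(\theta)=\theta$, read
\begin{equation}\label{laws}
\begin{split}
\partial_t(e+\theta)+\nabla\cdot(\Sigma+\theta\u+{\bf q})&=\f\cdot\u-\g\cdot\tau,\\
\partial_t\theta+\nabla\cdot(\theta\u+{\bf q})&\ge2\mu|D\u|^2+|\tau|^2 .
\end{split}
\end{equation}
Their difference is \eqref{local}, so (4) gives the following.

\begin{Corollary}
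For the data and forces of Theorem \ref{main} and any $T'>T$, no weak solution on $(0,T')$ admits a temperature and a heat flux for which \eqref{laws} holds in distributions with locally integrable densities and fluxes.
\end{Corollary}

We need weak--strong uniqueness. The relative energy method is standard (see \cite{Las}); we give the computation for our setting.

\begin{Lemma}\label{unique}
Let $(\vv,\bar\d)$ be a smooth solution of \eqref{EL}, \eqref{BC} on $\overline\Omega\times[0,T_1]$. Every weak solution with the same data and forces equals $(\vv,\bar\d)$ on $[0,T_1]$.
\end{Lemma}

\begin{proof}
Put $\ww=\u-\vv$, $\xi=\d-\bar\d$ and $\bar D=\partial_t+\vv\cdot\nabla$. Let $G,\bar G$ be the projections of $\g$ orthogonal to $\d,\bar\d$, so that $|G-\bar G|\le C|\xi|$. Add \eqref{global} for the two solutions, and subtract the equations for $\int\u\cdot\vv$ and $\int\nabla\d:\nabla\bar\d$. Integration by parts gives
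$$\int(\nabla\d\odot\nabla\d-\nabla\xi\odot\nabla\xi):\nabla\vv=-\int\Delta\d\cdot(\vv\cdot\nabla\bar\d)-\int\Delta\bar\d\cdot(\vv\cdot\nabla\xi).$$
Also $\d\cdot\bar D\bar\d=\xi\cdot\bar D\bar\d$ and $\bar\d\cdot\bar D\d=-\xi\cdot\bar D\d$. We obtain, in time-integrated form,
\begin{align*}
&\frac12\frac d{dt}\int(|\ww|^2+|\nabla\xi|^2)+\int|\tau-\bar\tau|^2\\
&\le-\int\Big[(\ww\otimes\ww+\nabla\xi\odot\nabla\xi):\nabla\vv+(\ww\cdot\nabla\xi)\cdot\bar\tau+(G-\bar G)\cdot(\tau-\bar\tau)\\
&\qquad\qquad+(|\nabla\d|^2-|\nabla\bar\d|^2)\,\xi\cdot\bar D\bar\d-|\nabla\bar\d|^2\xi\cdot\bar D\xi\Big].
\end{align*}
Here $\bar D\xi=\tau-\bar\tau+G-\bar G-\ww\cdot\nabla\d$. Since $|\xi|\le2$, both the right-hand side and $\frac d{dt}\int|\xi|^2=2\int\xi\cdot\bar D\xi$ are at most
$$\frac14\int|\tau-\bar\tau|^2+C\int(|\ww|^2+|\nabla\xi|^2+|\xi|^2).$$
Gronwall's inequality completes the proof.
\end{proof}

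\section{The linearized system at a harmonic map}

We identify $\R^2$ with $\mathbb C$, and write $\partial,\bar\partial$ for the complex derivatives, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\la y\ra=(1+|y|^2)^{1/2}$. Fix a radial cut-off $\chi\in C_0^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$.

For $k\in\mathbb Z$ and $j\ge0$, let $S^{k,j}$ be the Fr\'echet space of smooth functions on $\R^2$ with
$$|\nabla^iF|\le C_i\la y\ra^{k-i}(1+\log\la y\ra)^j\qquad(i\ge0),$$
and let $S^k=\bigcup_jS^{k,j}$. A linear map $S^k\to S^{k'}$ is called \emph{continuous} if it sends each $S^{k,j}$ continuously into some $S^{k',j'}$. All solutions constructed in this section depend linearly and continuously on the data. For elliptic equations it suffices to prove the bound with $i=0$, since the others follow from interior estimates on the balls $B_{\la y\ra/2}(y)$.

\begin{Lemma}\label{cauchy}
Let $F\in S^k$. If $k\le-3$, assume that $\int y^lF=0$ for $0\le l\le-k-3$, where $y^l$ is the complex power. Then $\bar\partial\Theta=F$ has a solution $\Theta\in S^{k+1}$. The same holds for $\partial$, with $\bar y^l$ in place of $y^l$.
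\end{Lemma}

\begin{proof}
Set
$$\Theta(y)=\frac1\pi\int\Big(\frac1{y-\zeta}+{\bf 1}_{|\zeta|>1}\sum_{l=0}^{k+1}\frac{y^l}{\zeta^{l+1}}\Big)F(\zeta)\,d\zeta ,$$
the sum being empty for $k\le-2$. Let $|y|\ge1$. If $k\ge-2$, the kernel is $O(|y|^{k+2}|\zeta|^{-k-3})$ for $|\zeta|>2|y|$, and elsewhere we estimate its terms separately. If $k\le-3$, the moment conditions allow us to subtract $\sum_{l=0}^{-k-3}\zeta^ly^{-l-1}$ from the kernel. It then becomes $O(|\zeta|^{-k-2}|y|^{k+1})$ for $|\zeta|<|y|/2$, and elsewhere we again estimate term by term. In both cases the result is $O(|y|^{k+1})$, with one extra logarithm.
\end{proof}

Put $a=4\la y\ra^{-4}$, so that $\int a=4\pi$, and define
$$\mathcal B(\psi,p)=(-\mu\Delta+a)\nabla^\perp\psi+\nabla p,\qquad L\phi=-4\la y\ra^4\partial\big(\la y\ra^{-4}\bar\partial\phi\big).$$
We use two facts about the Stokes system. First, if $\Delta^2\Phi=F$, then
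\begin{equation}\label{stokes}
\psi=-\mu^{-1}{\rm curl}\,\Phi,\quad p=\nabla\cdot\Delta\Phi\qquad\text{solve}\qquad-\mu\Delta\nabla^\perp\psi+\nabla p=F.
\end{equation}
Second, the Stokeslet $\psi_S=-\mu^{-1}y_2\log|y|$, $p_S=-2y_1/|y|^2$ solves this system with $F=-4\pi e_1\delta_0$.

\begin{Lemma}\label{brink}
{\rm(1)} For $k\ge1$ and $F\in S^{k-3}$, the equation $\mathcal B(\psi,p)=F$ has a solution $(\psi,p)\in S^k\times S^{k-2}$.

{\rm(2)} There are $(\Psi,\Pi)\in S^1\times S^{-1}$ and $c_0\in\R$ such that $\mathcal B(\Psi,\Pi)=0$, the field $B=\nabla^\perp\Psi$ is even, $\int aB=4\pi e_1$, and
\begin{equation}\label{far}
\Psi-(1-\chi)\psi_S+c_0y_2\in S^0,\qquad\Pi-(1-\chi)p_S\in S^{-2}.
\end{equation}
\end{Lemma}

\begin{proof}
(1) If $F\in S^s$ with $s\ge-2$, Lemma \ref{cauchy} gives $\Phi\in S^{s+4}$ with $\Delta^2\Phi=F$. Then \eqref{stokes} solves our equation up to the error $a\nabla^\perp\psi\in S^{s-2}$. After finitely many such steps we may assume that $F\in S^{-3}$.

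Let $\mathcal V$ be the Hilbert space of solenoidal fields with $\|v\|^2=\int(\mu|\nabla v|^2+a|v|^2)<\infty$. Poincar\'e's inequality on dyadic balls shows that the mean of $|v|^2$ over $B_r$ is at most $C\log(2+r)\|v\|^2$. So $F$ is a bounded functional on $\mathcal V$, and the Lax--Milgram lemma gives a unique weak solution $v\in\mathcal V$. Interior estimates give $v\in S^0$. Hence $v=\nabla^\perp\psi$ with $\psi\in S^1$, and $\nabla p\in S^{-2}$. Normalizing $p$ to vanish at infinity, we get $p\in S^{-1}$.

(2) Let $\tilde\psi=(1-\chi)\psi_S$ and $\tilde p=(1-\chi)p_S$. Then $F_0=-\mu\Delta\nabla^\perp\tilde\psi+\nabla\tilde p$ is smooth, has compact support, and $\int F_0=-4\pi e_1$. Let $v=\nabla^\perp\psi\in\mathcal V$ and $p$ solve $\mathcal B(\psi,p)=-\mathcal B(\tilde\psi,\tilde p)\in S^{-4}$, and put $(\Psi,\Pi)=(\tilde\psi+\psi,\tilde p+p)$. Constant fields belong to $\mathcal V$, and testing with them gives $\int aB=4\pi e_1$.

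Now $-\mu\Delta v+\nabla p=-F_0-aB$ lies in $S^{-4}$ and has integral zero. Its convolution with the Stokes fundamental solution therefore lies in $S^{-1}$. This convolution differs from $v$ by a biharmonic field of sublinear growth, that is, by a constant. By uniqueness in $\mathcal V$, the field $v$ is even and symmetric under reflection in the $y_1$-axis, so the constant has the form $c_0e_1$. Integrating $v-c_0e_1\in S^{-1}$ and $\nabla p\in S^{-3}$ gives \eqref{far}.
\end{proof}

\begin{Lemma}\label{linear}
{\rm(1)} There is $\Phi_0\in S^2$ with $L\Phi_0=e_1-B$.

{\rm(2)} For $k\ge1$ and $(F,G)\in S^{k-3}\times S^k$, the system
$$\mathcal B(\psi,p)=F,\qquad L\phi+\nabla^\perp\psi=G$$
has a solution $(\psi,p,\phi)\in S^k\times S^{k-2}\times S^{k+2}$. The solution operator can be chosen to commute with $O(2)$. In particular, for $O(2)$-equivariant data, $\psi=0$, $p$ is radial and $\phi$ is equivariant.
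\end{Lemma}

\begin{proof}
To solve $L\phi=G'\in S^k$, we solve $\partial\Theta=-aG'/16$ and then $\bar\partial\phi=\la y\ra^4\Theta$. By Lemma \ref{cauchy} this gives $\phi\in S^{k+2}$. No condition is needed for $k\ge2$. For $k=1$ we need $\int aG'=0$, and for $k=0$ we need $\int aG'=\int\bar y\,aG'=0$. Both conditions hold for $G'=e_1-B$, by Lemma \ref{brink}(2). This proves (1).

For (2), take $(\psi,p)$ from Lemma \ref{brink}(1) and put $G'=G-\nabla^\perp\psi$. If $k=1$, first add to $(\psi,p)$ the combination of $(\Psi,\Pi)$ and its rotation by a right angle that makes $\int aG'=0$. The system is invariant under $O(2)$, acting on $F,G,\phi$ as on vector fields, on $p$ as on a scalar and on $\psi$ as on a pseudoscalar. So we may average the solution operator over the group. An invariant pseudoscalar is zero.
\end{proof}

\section{Motion of a thin string in a wedge}

The \emph{residual} of a smooth triple $(\u,p,\d)$, with $\nabla\cdot\u=0$ and $|\d|=1$, is the pair
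\begin{equation}\label{res}
\f=\partial_t\u+\u\cdot\nabla\u-\mu\Delta\u+\nabla p+(\nabla\d)^T\tau,\qquad\g=\partial_t\d+\u\cdot\nabla\d-\tau .
\end{equation}
Since $\g\cdot\d=0$, the triple solves \eqref{EL} with these forces and $P=p-\frac12|\nabla\d|^2$.

\subsection{Coordinates and statement}
Let $\varrho$ be the distance to an axis in $\R^3$, let $z_2$ be the coordinate along the axis, and let $z_1=\varrho-R(t)$. We consider triples that depend only on $(z,t)$ and whose velocity has no swirl. Each plane through the axis is a plane of symmetry, so \emph{such a triple satisfies \eqref{BC} on every plane through the axis}. Put
$$\ep=1/R,\qquad\beta=(1+\ep z_1)^{-1}.$$
The velocity with components $u=\beta\nabla^\perp\psi$ is solenoidal. With $w=u-\dot Re_1$, the material derivative is $\partial_t+w\cdot\nabla$. The Navier--Stokes part of $\f$ is
$$\mathcal N(\psi,p)=\partial_tu+w\cdot\nabla u-\mu(\Delta u+\ep\beta\partial_1u-\ep^2\beta^2u_1e_1)+\nabla p .$$
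We also allow the \emph{flat case} $\ep=\dot R=0$, which describes triples independent of one Cartesian coordinate.

The thickness of the string is prescribed through a smooth function $n(t)\ge2$:
$$\lambda=e^{-n},\qquad\ell=\ell(n)=e^{-\sqrt n},\qquad\rho=(\lambda^2+|z|^2)^{1/2},\qquad y=z/\lambda .$$
Let $\sigma(\zeta)=(2\bar\zeta,1-|\zeta|^2)/(1+|\zeta|^2)\in\mathbb S^2$ and $\e=\sigma(0)$. The static string is
$$Q_n(z)=\sigma\big(\chi(z/\ell)\lambda/z\big).$$
We fix constants $\Lambda_0,\Lambda_1,\dots$ and assume that
\begin{equation}\label{adm}
|\partial_t^in|\le\Lambda_i\,n(\log n)^{2i}\qquad(i\ge1).
\end{equation}
In the non-flat case we also assume that
\begin{equation}\label{law}
\dot R=-\frac1R\Big(\frac n\mu+c_0\Big),\qquad\ep n\le\Lambda_0 .
\end{equation}
Since $\dot\ep=-\ep^2\dot R$, induction gives $|\partial_t^i\dot R|\le C_i(\log n)^{2i}$. So these derivatives are bounded both by powers of $n$ and by powers of $\log(1/\ep)$.

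We write $F\in\OO^k$, on a given subset of $\{|z|\le1\}$, if
$$|\partial_t^i\nabla^jF|\le Cn^C\rho^{k-j}\qquad(i,j\ge0).$$
Here $C$ may depend on $i$, $j$, $\mu$, the $\Lambda$'s and the integer $m$ below, but not otherwise on the functions $n$ and $R$. These classes multiply in the obvious way. They are preserved by $\partial_t$ and by $z\cdot\nabla$, and
$$\nabla\OO^k\subset\OO^{k-1},\qquad\lambda\OO^k\subset\OO^{k+1}\subset\OO^k,\qquad\beta-1\in\OO^1 .$$
If $F\in S^k$, then $\lambda^kF(y)\in\OO^k$, because $\log\la y\ra\le n+1$.

\begin{Proposition}\label{wedge}
For every $m\ge1$ there are $n_*$ and $C$, depending only on $m$, $\mu$ and the $\Lambda$'s, with the following property. Let $n\ge n_*$ satisfy \eqref{adm}. In the non-flat case assume \eqref{law}, and let $r_0\in(0,1]$ satisfy $\ell\le r_0/2$. Then there is a smooth triple $(u,p,D)$, with $u=\beta\nabla^\perp\psi$, such that:
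\begin{enumerate}
\item $D=\e$ for $|z|\ge\ell$, and $(u,p)=0$ for $|z|\ge r_0$. In the flat case $u\equiv0$, and $p=0$ for $|z|\ge\ell$.
\item $D\in\OO^0$, $\nabla D\in\lambda\OO^{-2}$ and $|\nabla D(0,t)|\ge1/\lambda$.
\item The space-time derivatives of order at most $m$ of the residual, in fixed Cartesian coordinates, are bounded by $C\lambda^{1/2}+C(r_0)\ep^{1/2}$.
\item On a time interval where $n$ equals a constant $n'$, the triple differs from $(0,0,Q_{n'})$ by $O(\ep)$ in every $C^k$ norm, with constants that may depend on $n'$, $k$ and $r_0$. In the flat case the two coincide there.
\end{enumerate}
\end{Proposition}

\subsection{Proof of Proposition \ref{wedge}}
Near $z=0$ we look for $D=\sigma(\lambda/Z)$ with $Z-z\in\OO^2$. Put $M=m+4$. For $|z|\le2^M\ell$ and $n_*$ large, we have $|Z-z|\le Cn^C\rho^2\le\rho/4$. Hence $(\lambda^2+|Z|^2)^{-1}\in\OO^{-2}$ there. Define
\begin{align*}
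\mathcal D&=\partial_tZ+\dot nZ+(w-\ep\beta e_1)\cdot\nabla Z-\Delta Z+\frac{8\bar Z\,\partial Z\,\bar\partial Z}{\lambda^2+|Z|^2},\\
\mathcal F&=\mathcal N(\psi,p)+\frac{4\lambda^2}{(\lambda^2+|Z|^2)^2}\,{\rm Re}\Big[\overline{\nabla Z}\,(\partial_tZ+\dot nZ+w\cdot\nabla Z)\Big].
\end{align*}
In the conformal coordinate $Z/\lambda$ on $\mathbb S^2$, the residual \eqref{res} becomes
\begin{equation}\label{chart}
\g=\frac{\partial D}{\partial Z}[\mathcal D],\qquad\f=\mathcal F-(\nabla D)^T\g .
\end{equation}
Here $\partial D/\partial Z\in\lambda\OO^{-2}$ is the real differential of $Z\mapsto\sigma(\lambda/Z)$. Let $\mathcal B_\lambda$ and $L_\lambda$ be the operators of Section 3 with $a$ replaced by $a_\lambda=4\lambda^2\rho^{-4}$ and $\la y\ra$ replaced by $\rho$. Thus $L_\lambda=-\Delta+8\bar z\rho^{-2}\bar\partial$.

\medskip\noindent{\it Step 1. The outer flow.}
Let $\mathcal P_k$ be the span of the functions $r^k(\log r)^je^{il\vartheta}$, with $j\ge0$ and $l\in\mathbb Z$, where $z=re^{i\vartheta}\ne0$. On each angular mode, $r^2\Delta$ is a constant coefficient operator in $\log r$. Hence $\Delta:\mathcal P_{k+2}\to\mathcal P_k$ is onto. By \eqref{stokes}, the Stokes system with right-hand side in $\mathcal P_{k-2}$ has a solution $(\psi,p)\in\mathcal P_{k+1}\times\mathcal P_{k-1}$, which we choose linearly. Set
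$$\psi^\out=\ep\psi_S(z)+\sum_{k=1}^{m+3}\psi_k,\qquad p^\out=\ep p_S(z)+\sum_{k=1}^{m+3}p_k ,$$
with $(\psi_k,p_k)\in\mathcal P_{k+1}\times\mathcal P_{k-1}$. Expand $\beta$ in powers of $\ep z_1$. The component of $\mathcal N(\psi^\out,p^\out)$ in $\mathcal P_{k-2}$ is the Stokes operator applied to $(\psi_k,p_k)$, plus terms that involve only smaller indices. We choose $(\psi_k,p_k)$ recursively so that these components vanish.

All coefficients are $\ep$ times polynomials in $\ep,\dot R,\ddot R,\dots$. Therefore $F^\out=\mathcal N(\psi^\out,p^\out)$ satisfies
\begin{equation}\label{outer}
|\partial_t^i\nabla^jF^\out|\le C\ep\,\big(\log(1/\ep)\big)^C\,|z|^{m+1-j}\qquad(0<|z|\le1).
\end{equation}
Put $F^*=(1-\chi(y))F^\out$. In the flat case all these functions are zero.

\medskip\noindent{\it Step 2. The first approximation.}
Set $Z=z$ and
\begin{align*}
\psi&=\ep\lambda\Psi(y)-\dot Rz_2+(1-\chi(y))\big(\psi^\out-\ep\psi_S(z)\big),\\
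p&=\ep\lambda^{-1}\Pi(y)+(1-\chi(y))\big(p^\out-\ep p_S(z)\big).
\end{align*}
Then $u\in\OO^0$ and $w-\ep B(y)\in\OO^1$. We have $\lambda\psi_S(y)=\psi_S(z)-nz_2/\mu$. So the law of motion \eqref{law} is exactly the condition under which the terms linear in $z_2$ cancel, and \eqref{far} gives
\begin{equation}\label{match}
\psi-\psi^\out\in\lambda\OO^0,\qquad p-p^\out\in\lambda\OO^{-2}\qquad\text{for }\lambda\le|z|\le1 .
\end{equation}
We claim that
\begin{equation}\label{first}
\mathcal F-F^*\in\lambda\OO^{-2},\qquad\mathcal D-\ep(B(y)-e_1)\in\OO^1 .
\end{equation}
The second relation holds because $\mathcal D=\dot nz+w-\ep\beta e_1$. For the first, note that
$$\mathcal F=\mathcal N+a_\lambda(w+\dot nz)=\mathcal N+\ep a_\lambda B(y)+\lambda^2\OO^{-3}.$$
For $|z|\le2\lambda$, the equation $\mathcal B(\Psi,\Pi)=0$ cancels the terms of order $-2$. The remaining terms lie in $\OO^{-1}$, which equals $\lambda\OO^{-2}$ in this region. For $|z|\ge\lambda$, by \eqref{match}, $\mathcal N(\psi,p)-F^\out$ equals the Stokes operator applied to $(\psi-\psi^\out,p-p^\out)$, up to an error in $\lambda\OO^{-2}$. This Stokes term is $-\ep a_\lambda B(y)$. Thus \eqref{first} holds.

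\medskip\noindent{\it Step 3. Improving the residual.}
Suppose that $u\in\OO^0$ and $Z-z\in\OO^2$. Add to $(\psi,p,Z)$ increments
$$(\psi',p',Z')\in\lambda\OO^k\times\lambda\OO^{k-2}\times\OO^{k+2},$$
where either $k\ge1$, or $k=0$ and $\psi'=p'=0$. The resulting increments of $\mathcal F$ and $\mathcal D$ are
\begin{equation}\label{incr}
\mathcal F'=\mathcal B_\lambda(\psi',p')+\lambda\OO^{k-2},\qquad\mathcal D'=L_\lambda Z'+\nabla^\perp\psi'+\OO^{k+1}.
\end{equation}
Indeed, $\nabla^\perp\psi'\in\lambda\OO^{k-1}\subset\OO^k$. Apart from the Stokes operator, each term of $\mathcal N$ takes at most one space derivative of this field or contains the factor $\beta-1$. So these terms change by elements of $\lambda\OO^{k-2}$.

In the last term of $\mathcal F$, the prefactor is $a_\lambda(1+\OO^1)$, we have $\nabla Z=\nabla z+\OO^1$, and $Z'$ causes relative changes in $\OO^{k+1}$. So this term changes by $a_\lambda\nabla^\perp\psi'+\lambda^2\OO^{k-3}$.

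Finally, write the last term of $\mathcal D$ as $H\bar\partial Z$. Then $H=8\bar z\rho^{-2}+\OO^0$, the increment of $H$ lies in $\OO^k$, and $\bar\partial Z\in\OO^1$. The other terms of $\mathcal D$ are immediate. This proves \eqref{incr}.

We first add $Z'=\ep\lambda^2\Phi_0(y)$. By \eqref{first}, \eqref{incr} and Lemma \ref{linear}(1), we obtain the case $k=1$ of
\begin{equation}\label{ind}
\mathcal F-F^*\in\lambda\OO^{k-3},\qquad\mathcal D\in\OO^k\qquad\text{for }|z|\le2^{M-k}\ell .
\end{equation}
Assume \eqref{ind} for some $k<M$. Multiply both functions by $\chi(z/(2^{M-k}\ell))\in\OO^0$, and write the products as $-\lambda^{k-2}F(y,t)$ and $-\lambda^kG(y,t)$. Each seminorm of each time derivative of $(F,G)$ in $S^{k-3,0}\times S^{k,0}$ is at most $Cn^C$. Let $(\hat\psi,\hat p,\hat\phi)$ be given by Lemma \ref{linear}(2). The solution operator does not depend on time, so the increments
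$$\psi'=\lambda^{k+1}\hat\psi(y,t),\qquad p'=\lambda^{k-1}\hat p(y,t),\qquad Z'=\lambda^{k+2}\hat\phi(y,t)$$
lie in the required classes. By \eqref{incr} they yield \eqref{ind} for $k+1$, and they preserve \eqref{match}. After finitely many steps \eqref{ind} holds with $k=M$.

\medskip\noindent{\it Step 4. Cutting off.}
Let $\zeta=\chi(z/\ell)$ and $\zeta_0=\chi(z/r_0)$; in the flat case take $\zeta_0=1$. The final triple is given by $D=\sigma(\zeta\lambda/Z)$ and by the stream function and pressure
$$\zeta\psi+(1-\zeta)\zeta_0\psi^\out,\qquad\zeta p+(1-\zeta)\zeta_0p^\out .$$

For $|z|\le\ell/2$, \eqref{chart} and \eqref{ind} give $\g\in\lambda\OO^m$ and $\f-F^*\in\lambda\OO^m$. The derivatives of these two functions up to order $m$ are thus $O(\lambda n^C)$. Those of $F^*$ are $O(\ep\log^C(1/\ep))$ by \eqref{outer}. Here time derivatives of $\chi(y)$ produce powers of $n$ only where $|z|\le\lambda$, and the spare factor $|z|$ in \eqref{outer} absorbs them.

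For $|z|\ge\ell/2$, by \eqref{match}, the triple differs from the one given by $(\zeta_0\psi^\out,\zeta_0p^\out,\e)$ by $O(\lambda\ell^{-C})$ in each $C^k$ norm. So the two residuals differ by $O(\lambda\ell^{-C})$. The residual of the latter triple equals $F^\out$ for $|z|\le r_0/2$. For $|z|\ge r_0/2$ it is bounded, with its derivatives, by $C(r_0)\ep\log^C(1/\ep)$.

In fixed coordinates $\partial_t$ is replaced by $\partial_t-\dot R\partial_1$. This costs a power of $n$ or of $\log(1/\ep)$, whichever we prefer. Since $\lambda\ell^{-C}=e^{-n+C\sqrt n}\le C'\lambda^{1/2}$, we obtain (3).

Property (2) follows from $Z-z\in\OO^2$. In the flat case the residuals are $O(2)$-equivariant at every step, so $\psi=0$ by Lemma \ref{linear}(2). This completes (1). Finally, the construction is local in time. Where $n\equiv n'$, the first approximation and the functions in \eqref{ind} are $O(\ep)$ with all derivatives. By induction, so are all the increments. This gives (4). \qed

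\subsection{Changing the thickness}

\begin{Lemma}\label{scale}
Let $J$ be a compact interval. Any two numbers $n_1,n_2\ge2$ can be joined on $J$ by a smooth monotone function $n$ that is constant near the endpoints, depends continuously on $(n_1,n_2)$, and satisfies \eqref{adm} with constants depending only on $|J|$.
\end{Lemma}

\begin{proof}
By reversing time we may assume that $n_1\le n_2$. Let $b$ be the smooth step $e^{-1/s}/(e^{-1/s}+e^{-1/(1-s)})$, rescaled to the middle third of $J$. It satisfies $|\partial_t^ib|\le C_i(1-b)(1+|\log(1-b)|)^{2i}$. Put $1/n=(1-b)/n_1+b/n_2$. With $\omega=(1-b)/n_1\le1/n$, we get
$$|\partial_t^i(1/n)|\le C_i\,\omega(1+|\log\omega|)^{2i}\le C_i'\,n^{-1}(\log n)^{2i}.$$
The chain rule gives \eqref{adm}.
\end{proof}

We call the triple given by the flat case of Proposition \ref{wedge}, for such a function $n$, a \emph{scale change} from $n_1$ to $n_2$. It has zero velocity, and it equals $(0,0,Q_{n_1})$ and $(0,0,Q_{n_2})$ near the two ends of $J$.

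\section{Construction of the domain and the forces}

We write $x=(x',x_3)$. The size of a residual in $C^j$ means $\|\f\|_{C^j}+\|\g\|_{C^j}$.

\subsection{The loops and the time intervals}
Fix a small $\eta>0$. Let $A_0\subset[\eta,1-\eta]$ be a Cantor set that contains both endpoints and has measure greater than $1-3\eta$. Define the comb
$$A=\big(A_0\times[\eta,1-\eta]\big)\cup\big([\eta,1-\eta]\times\{\eta\}\big),\qquad o=(\eta,\eta),\qquad S=A\times[0,1].$$
For $j\ge m$, let $U_j$ be the set of points within distance $2^{-j}\eta$ of $A$, in the maximum norm, that lie in the closed sector $-2^{-j}\le\arg(x'-o)\le\pi/2+2^{-j}$. Its boundary $\Gamma_j$ is a simple closed polygon in $(0,1)^2$ with a vertex at $o$. We have $U_{j+1}\setminus\{o\}\subset{\rm int}\,U_j$ and $\bigcap_jU_j=A$. So the loops $\Gamma_j$ meet one another, and $A$, only at $o$. As $A$ has empty interior, $\Gamma_j\to A$ in the Hausdorff distance.

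Write $[0,1]\setminus K$ as a union of nondegenerate compact intervals $I_j$, $j\ge m$, that have disjoint interiors and form a locally finite family in $[0,1]\setminus K$. Then $|I_j|\to0$. Every neighbourhood of a point of $K$ contains infinitely many $I_j$, and so does every left neighbourhood of $T$. During $I_j$ the string will go once around $\Gamma_j$.

\subsection{Ramps}
Let $\Omega_0$ be a smooth domain with
$$[0,1]^2\times(0,1)\subset\Omega_0\subset(-\eta,1+\eta)^2\times(0,1).$$
The domain $\Omega$ is obtained by replacing the top face over $(0,1)^2$ with the graph $x_3=1+h(x')$, for a small $h\in C_0^\infty((0,1)^2)$. If $\eta$ is small and $|h|\le\eta$, then $|S|>(1-\delta)|\Omega|$.

Let $\gamma=[\mathsf a,\mathsf b]\subset(0,1)^2$ be a segment, and let $r_0,\ep_0>0$ be small. Put ${\bf t}=(\mathsf a-\mathsf b)/|\mathsf a-\mathsf b|$ and $s=(x'-\mathsf b)\cdot{\bf t}$. Choose a cut-off $\chi_\gamma(x')$ that equals $1$ on the $3r_0$-neighbourhood of $\gamma$ and is supported in its $4r_0$-neighbourhood. The \emph{ramp} over $\gamma$ is
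$$h_\gamma=\ep_0s\chi_\gamma .$$
Over the smaller neighbourhood, the top and the bottom lie in two planes through the axis $\{s=-1/\ep_0,\ x_3=0\}$. The distance to this axis is $\varrho=((s+1/\ep_0)^2+x_3^2)^{1/2}$.

We need a projection to the plane whose fibres meet both walls orthogonally. For $0\le x_3\le2$ put
$$Y=x'+\chi_\gamma\,(\varrho-1/\ep_0-s)\,{\bf t},\qquad N=\partial_3-\nabla h_\gamma\cdot\nabla_{x'} .$$
Then $\partial_3Y=0$ on the bottom. The function $q(x')=(NY)(x',1+h_\gamma)$ vanishes over the smaller neighbourhood and outside ${\rm supp}\,\chi_\gamma$. Define
$$\Xi_\gamma=Y-x'-\frac{\kappa(x_3-1-h_\gamma)}{1+|\nabla h_\gamma|^2}\,q,$$
where $\kappa\in C_0^\infty(-\frac12,\frac12)$ is the identity near $0$. The map $x'+\Xi_\gamma$ has zero normal derivative on both walls. Over the smaller neighbourhood it is the axisymmetric projection, with $\bf t$-coordinate $\varrho-1/\ep_0$ relative to $\mathsf b$. For fixed $\gamma$ and $r_0$, both $h_\gamma$ and $\Xi_\gamma$ are $O(\ep_0)$ in every $C^k$ norm.

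We shall place one ramp on each edge of each loop, with disjoint supports that avoid $A$ and all vertices. Let $h_j$ and $\Xi_j$ be the sums over the edges of $\Gamma_j$, and set
$$h=\sum_jh_j,\qquad\Xi=x'+\sum_j\Xi_j .$$
We shall arrange that
\begin{equation}\label{small}
\|h_j\|_{C^{j+5}}+\|\Xi_j\|_{C^{j+5}}\le2^{-j-2}\eta .
\end{equation}
Then $\Omega$ and $\Xi$ are smooth, and $\partial_\nu\Xi=0$ on the top and bottom over $(0,1)^2$. For each $x_3$, the map $\Xi(\cdot,x_3)$ is a homeomorphism of the plane that fixes $A$ and the vertices, and it differs from the identity by a map with Lipschitz constant at most $\frac12$.

The \emph{lift} of a planar triple $(0,p,D)$, equal to $(0,0,\e)$ outside a small disc in $(0,1)^2$, is $(0,p\circ\Xi,D\circ\Xi)$. It satisfies \eqref{BC}.

\begin{Lemma}\label{lift}
Suppose that $\sum_{i<j}\Xi_i=0$ over $B(o,4\ell(\bar n))$. Take a scale change centred at $o$ between any two values at least $\bar n$, given by Proposition \ref{wedge} with $m=j$ on an interval $J$. Then the residual of its lift is at most $Ce^{-\bar n/2}$ in $C^j$, where $C$ depends only on $j$, $\mu$ and $|J|$.
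\end{Lemma}

\begin{proof}
Let $(\f^\flat,\g^\flat)$ be the planar residual. By the chain rule, the residual of the lift is
$$\g=\g^\flat\circ\Xi-\mathcal E,\qquad\f=(\nabla\Xi)^T\f^\flat\circ\Xi+\nabla(D\circ\Xi)^T\mathcal E,$$
where
$$\mathcal E=(\nabla\Xi^k\cdot\nabla\Xi^l-\delta^{kl})\big(\partial_{kl}D+(\partial_kD\cdot\partial_lD)D\big)\circ\Xi+\Delta\Xi^k\,(\partial_kD)\circ\Xi .$$
Each $\Xi_i$ vanishes near the line $x'=o$. So \eqref{small} and Taylor's formula give $|\nabla^k(\Xi-x')|\le C|x'-o|^{j+5-k}$ for $k\le j+5$ on the region in question. Also $|\Xi-o|$ is comparable to $|x'-o|$. By Proposition \ref{wedge}(2), the derivatives of order at most $j$ of $\mathcal E$ and of $\nabla(D\circ\Xi)^T\mathcal E$ are $O(\lambda n^C)$. Proposition \ref{wedge}(3) bounds the other terms.
\end{proof}

\subsection{One excursion}
Divide $I_j$ into equal intervals: one at each end, and five for each edge of $\Gamma_j$. We use Proposition \ref{wedge} with $m=j$. For an edge $[v,v']$ we shall choose a subsegment $\gamma=[\mathsf a,\mathsf b]$, with $\mathsf a$ close to $v$ and $\mathsf b$ close to $v'$, and numbers $n_j\le n_j'$. The five moves for this edge are:
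\begin{itemize}
\item[(a)] the lift of $(0,0,Q_{n_j}(\cdot-X(t)))$, where $X$ moves along the edge from $v$ to $\mathsf a$ and is constant near the ends of the time interval;
\item[(b)] the lift of a scale change at $\mathsf a$ from $n_j$ to $n_j'$;
\item[(c)] a \emph{slide} from $\mathsf a$ to $\mathsf b$;
\item[(d)] the lift of a scale change at $\mathsf b$ from $n_j'$ to $n_j$;
\item[(e)] a move like (a), from $\mathsf b$ to $v'$.
\end{itemize}

To define the slide, divide its time interval into five equal parts. Let $n=n_j'$ on the first and last parts, let $n=\hat n$ on the middle part, and interpolate by Lemma \ref{scale}. Solve the equation in \eqref{law} with initial value $R=1/\ep_0+|\mathsf a-\mathsf b|$. The total decrease of $R^2$ is $2\int(n/\mu+c_0)\,dt$. So, for $\ep_0$ small, the intermediate value theorem gives $\hat n\ge n_j'$ for which the final value of $R$ is $1/\ep_0$. Moreover $\ep_0\hat n$ is bounded in terms of $\mu$ and the length of the time interval. Thus \eqref{adm} and \eqref{law} hold with constants $\Lambda_i$ that depend only on $\mu$ and that length.

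Apply Proposition \ref{wedge} about the axis of the ramp. Rotate the target about $\e$ to compensate for the angle between $\bf t$ and $e_1$. For $\ep_0$ small, the triple is trivial outside the region where the walls are planes through the axis, so it satisfies \eqref{BC}.

On the first and last parts $\dot R=O(\ep_0)$. By Proposition \ref{wedge}(4), the triple is there $O(\ep_0)$-close to the lift of $(0,0,Q_{n_j'})$ centred at $\mathsf a$, respectively $\mathsf b$. On these parts we interpolate in time to those lifts, linearly for $(\u,p)$, and linearly followed by normalization for $\d$. This preserves incompressibility and \eqref{BC}, and changes the residual by $O(\ep_0)$.

\subsection{Choice of the parameters}
Put $\delta_j=2^{-j-2}\delta$. By induction on $j$, we choose the parameters in the following order.

\smallskip\noindent{\it (i) The number $n_j\ge\max(j,n_{j-1})$.} We take it larger than $n_*$, and so large that the term $C\lambda^{1/2}$ in Proposition \ref{wedge}(3) and the bound in Lemma \ref{lift} are at most $\delta_j$ for $n\ge n_j$. We also require that the discs $B(v,4\ell(n_j))$, for the vertices $v$ of $\Gamma_j$, lie in $(0,1)^2$ and miss the ramps of the earlier loops.

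\smallskip\noindent{\it (ii) The points $\mathsf a,\mathsf b$.} We take them within $\ell(n_j)$ of $v,v'$, and so close that the planar residuals of (a) and (e) are at most $2\delta_j$ in $C^j$. This is possible because these residuals tend to that of the static string $Q_{n_j}$, which is at most $\delta_j$.

\smallskip\noindent{\it (iii) The width $r_0=r_j$.} We take it so small that the closed $4r_j$-neighbourhoods of the segments $\gamma\subset\Gamma_j$ lie in $(0,1)^2$ and are pairwise disjoint. They must also miss $A$, all vertices, the other loops and the earlier neighbourhoods. This is possible because $\gamma$ is disjoint from the compact set $A\cup\bigcup_{i\ne j}\Gamma_i$. Note that $r_j\to0$.

\smallskip\noindent{\it (iv) The number $n_j'\ge n_j$,} with $\ell(n_j')\le r_j/2$. The planar triples in (a), (b), (d), (e) are now fixed smooth functions, and their lifts are trivial outside the discs of (i). Hence there is $\kappa_j>0$ such that these lifts have residual at most $3\delta_j$ in $C^j$ whenever $\|\Xi-x'\|_{C^{j+2}}\le\kappa_j$ over those discs.

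\smallskip\noindent{\it (v) The slope $\ep_0=\ep_j$.} We take it so small that the slides are defined and have residual at most $4\delta_j$ in $C^j$, that \eqref{small} holds, and that $\|\Xi_j\|_{C^{j+2}}\le2^{-j}\min_{i\le j}\kappa_i$.

\smallskip
The discs of (i) for $\Gamma_j$ meet only ramps of loops of index at least $j$. So the condition in (iv) is satisfied for every $j$.

It remains to fill the first and last subintervals of $I_j$. To a common endpoint of $I_j$ and $I_{j'}$ we assign the value $\max(n_j,n_{j'})$. To an endpoint $0$ or $1$ of $I_j$ we assign $n_j$. On these two subintervals we use lifted scale changes at $o$ between the endpoint value and $n_j$. Lemma \ref{lift} applies to them.

Each move is static near the ends of its time interval, and consecutive moves agree there. We have therefore constructed a smooth triple on $\overline\Omega\times([0,1]\setminus K)$ that satisfies \eqref{BC} and whose residual obeys
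\begin{equation}\label{force}
\|\f\|_{C^j(\overline\Omega\times I_j)}+\|\g\|_{C^j(\overline\Omega\times I_j)}\le2^{-j}\delta\qquad(j\ge m).
\end{equation}

\section{Convergence and the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For $t\in K$ set $\u=0$, $\d=\e$ and $\f=\g=0$. Put $\d_0=\d(\cdot,0)$, and note that $\u(\cdot,0)=0$. By \eqref{force}, every derivative of $(\f,\g)$ tends to zero uniformly as $t$ approaches $K$. The mean value theorem on the components of $[0,1]\setminus K$ then shows that $\f,\g\in C^\infty(\overline\Omega\times[0,1])$. Their size in $C^m$ is at most $\delta$.

\medskip\noindent{\it Approximation by classical solutions.}
Let $k$ be so large that the intervals containing $0$ and $1$ have index at most $k$. Choose $N_k$ larger than all the endpoint values of the intervals $I_j$ with $j\le k$. Define $(\u_k,p_k,\d_k)$ as follows. On $I_j$ with $j\le k$, keep the triple of Section 5. On $I_j$ with $j>k$, replace each endpoint value by its minimum with $N_k$, and join the two values by a lifted scale change at $o$. For $t\in K$, take the lift of $(0,0,Q_{N_k})$ centred at $o$.

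Since $n_j\to\infty$, all but finitely many of these scale changes are static with value $N_k$. So $(\u_k,\d_k)$ is smooth on $\overline\Omega\times[0,1]$ and has data $(0,\d_0)$. In each non-static scale change on $I_j$, both values are at least $n_j$. By Lemma \ref{lift}, the residual $(\f_k,\g_k)$ is at most $2^{-k}$ in $C^k$ outside $\bigcup_{j\le k}I_j$. Together with \eqref{force}, this gives $(\f_k,\g_k)\to(\f,\g)$ in $C^\infty$.

The energy identity and Korn's inequality bound $\u_k$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$, $\d_k$ in $L^\infty_tH^1_x$ and $\tau_k$ in $L^2_tL^2_x$. For each $t\notin K$, we have $(\u_k,\d_k)(t)=(\u,\d)(t)$ once $k$ is large. For $t\in K$, the approximation is static near $t$, with $\u_k=0$, $\d_k(t)\rightharpoonup\e$ in $H^1$ and $\tau_k=-\g_k\to0$. At such times its momentum equation also gives
$$\int_\Omega\nabla\d_k\odot\nabla\d_k:\nabla\varphi=-\int_\Omega\f_k\cdot\varphi\longrightarrow0$$
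for every smooth solenoidal $\varphi$ with $\varphi\cdot\nu=0$.

Thus each spatial integral in the weak formulation converges for every $t$, and is bounded in $L^2(0,1)$. We may pass to the limit by Vitali's theorem, and \eqref{global} follows from Fatou's lemma. So $(\u,\d)$ is a weak solution, and (2) holds.

\medskip\noindent{\it The singular set.}
During $I_j$, we have $(\u,\d)=(0,\e)$ outside an $o(1)$-neighbourhood of $S$ as $j\to\infty$. Hence $(\u,\d)$ is smooth outside $S\times K$.

Conversely, every point of $\Gamma_j$ is within distance $o(1)$ of a position $X$ taken by the centre of the string during the middle three parts of a slide. By Proposition \ref{wedge}(2), at that time $|\nabla\d|\ge ce^{n_j}$ on the fibre $\{\Xi=X\}$. Since $\Gamma_j\to A$ and $\Xi=x'$ over $A$, every $x_0\in S$ is within $o(1)$ of such a fibre. Every neighbourhood of a point of $K$ contains infinitely many $I_j$, and this proves (1). The same is true of every left neighbourhood of $T$, which together with Lemma \ref{unique} proves (3).

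\medskip\noindent{\it Failure of the local energy inequality.}
Let $\varphi\ge0$ be supported in a small ball about $(o,\frac12)$ and equal to $1$ near this point. At the endpoints of $I_j$, the director is the lift of a string $Q_n$ centred at $o$, with $n\ge n_j$. So $\int\varphi\,e\ge c>0$ at these times when $j$ is large. Each $\Gamma_j$ also has a vertex at distance at least $\frac12$ from $o$. When the string rests there, $\int\varphi\,e=0$. Consequently
\begin{equation}\label{osc}
0=\liminf_{t\uparrow T}\int_\Omega\varphi\,e<\limsup_{t\uparrow T}\int_\Omega\varphi\,e .
\end{equation}

Suppose that a suitable weak solution exists on $(0,T')$ with $T'>T$. By (3) it equals $(\u,\d)$ before time $T$. By \eqref{local}, the function
$$t\longmapsto\int_\Omega\varphi\,e(t)-\int_{T/2}^t\int_\Omega\big(\Sigma\cdot\nabla\varphi+\varphi(\f\cdot\u-\g\cdot\tau)\big)$$
is nonincreasing on $(T/2,T)$. It is also bounded, and the second term has a limit as $t\uparrow T$, because $\Sigma$ is integrable on ${\rm supp}\,\varphi\times(T/2,T)$. Hence $\int\varphi\,e$ has a limit as $t\uparrow T$. This contradicts \eqref{osc} and proves (4).
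\end{proof}

\end{document}
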